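# Landau damping for the relativistic Vlasov–Maxwell system on the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the small Gevrey perturbations of a homogeneous plasma on $\mathbb T^3$ that are Landau damped by the relativistic Vlasov–Maxwell system. Light waves cannot leave the torus and outrun every particle, so damping cannot hold for all small data. We show that for every small, compactly supported perturbation of the distribution function in Gevrey-$\frac1s$, $s>1/3$, exactly one small choice of the transverse field and of a finite-dimensional correction gives a solution with a small damping norm. The equilibrium may be linearly unstable. Near Penrose-stable equilibria, these solutions converge to solutions of Vlasov–Poisson as the speed of light tends to infinity, uniformly for $t\ge0$. The proof couples the paraproduct method of Bedrossian, Masmoudi and Mouhot to a radiation condition imposed at $t=\infty$.

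**Contents.** 1. Introduction. 2. Outline of the proof. 3. Toolbox. 4. Linear damping in Gevrey regularity. 5. Energy estimates. 6. Analysis of the echoes and of the radiation. 7. Final steps of the proof.

## 1. Introduction

A collisionless relativistic plasma in a fixed neutralizing background on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ obeys

$$
\begin{cases}
\partial_t\mathfrak f+v\cdot\nabla_x\mathfrak f+\nabla_v\cdot\big(J(v)(E+v\times B)\,\mathfrak f\big)=0,\\
\partial_tE=c^2\nabla\times B-\int v\,\mathfrak f\,dv,\qquad \partial_tB=-\nabla\times E,\\
\nabla\cdot E=\int\mathfrak f\,dv-n_0,\qquad \nabla\cdot B=0 .
\end{cases}\tag{1.1}
$$

Here $c\ge1$ is the speed of light and $\mathfrak f$ is the density with respect to the velocity $v$, $|v|<c$. The matrix
$$J(v)=(1-|v|^2/c^2)^{1/2}(I-v\otimes v/c^2)$$
is the derivative of velocity with respect to momentum. Other box sizes reduce to this one by scaling. We write $F=(E,B)$ and $\mathfrak f=\mu(v)+h$, where $\mu\ge0$, $\int\mu=n_0>0$ and $\int v\mu=0$.

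For the electrostatic model, nonlinear Landau damping on the torus is well understood. Mouhot and Villani [14] proved it for analytic and nearly analytic data. Bedrossian, Masmoudi and Mouhot [3] reached $s>1/3$. Grenier, Nguyen and Rodnianski [8] shortened the proof, and Ionescu, Pausader, Wang and Widmayer [12] obtained $s=1/3$. Young [20] treated relativistic particles with an electrostatic field. All these results assume that the linearized field decays for every datum. Electrostatic solutions with a prescribed final state are constructed in [4, 5, 11, 12]. For the whole space see [1, 13].

Less is known for (1.1). Global regularity on $\mathbb R^3$ has recently been announced in [16], without a description of the asymptotics. Han-Kwan, Nguyen and Rousset analyzed linear damping on $\mathbb R^3$ [10]. On the torus they obtained nonlinear bounds for well-prepared data up to times polynomial in $c$ [9]. The limit $c\to\infty$ is classical on bounded time intervals [2, 6, 17], and Smith [19] proved it uniformly in time for a linearized problem. To our knowledge, no theorem on nonlinear Landau damping for (1.1) on the torus has been published.

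The obstruction is already linear. Every sufficiently high Fourier mode carries transverse waves that resonate with no particle and oscillate forever. One must therefore ask which data are damped. We answer this question in a neighborhood of the equilibrium.

### 1.1 The main results

Fix $s_1\in(1/3,1)$. Let $\mathfrak G$ be the class of functions satisfying $|\partial^\beta u|\le C^{|\beta|+1}\beta!^{1/s_1}$ for some $C$. For $s<s_1$ set
$$\langle k,\eta\rangle=1+|k|+|\eta|,\qquad \|u\|_{\mathcal G^\lambda}=\big\|e^{\lambda\langle k,\eta\rangle^s}\hat u_k(\eta)\big\|_{\ell^2_kL^2_\eta}.$$
For functions of $x$ alone, take $\eta=0$.

We assume that $\mu\in\mathfrak G$ is supported in $\{|v|\le V_0\}$, with $V_0<c$. Put $g=\nabla_v\cdot(J\mu)$ and $\Omega=\int J\mu\,dv$. For $k\ne0$ let $e=k/|k|$, let $\perp$ denote projection onto $k^\perp$, and let $\varpi(v)=(1,-v^\perp)$. The dispersion matrix acts on $\mathbb C\oplus k^\perp$:

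$$
\mathcal D(z,k)=\begin{pmatrix}|k|^2&0\\0&|k|^2(z^2-c^2)-\Omega^\perp\end{pmatrix}-\int\varpi\otimes\varpi\,\frac{e\cdot g}{e\cdot v-z}\,dv.\tag{1.2}
$$

The variable $z$ is the phase velocity. For real $z$ with $|z|>V_0$, this matrix is real symmetric.

**Definition 1.1.** The equilibrium satisfies *condition* **(S)** if there is $V\in(V_0,c)$ such that for every $k\neq0$:

- (a) $\det\mathcal D(z+i0,k)\ne0$ for $z\in[-V,V]$;
- (b) at each real zero $z_0$ of $\det\mathcal D$ with $|z_0|>V$, the form $\partial_z\mathcal D(z_0,k)$ is definite on $\ker\mathcal D(z_0,k)$.

Part (b) holds at every simple zero. Zeros with $\operatorname{Im}z>0$, that is, linear instabilities, are allowed.

A real triple $X=(h,E,B)$ is *admissible* if $h$ is supported in $\{|v|\le V_0\}$ and
$$\textstyle\iint h=0,\qquad \nabla\cdot E=\int h\,dv,\qquad\nabla\cdot B=0,\qquad\int B\,dx=0.$$
Let $E^\perp$ be the divergence-free part of $E$, including its mean. Given $\lambda_0>\lambda'>0$, set
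$$\|X\|=\|h\|_{\mathcal G^{\lambda_0}}+\|E^\perp\|_{\mathcal G^{\lambda_0}}+c\|B\|_{\mathcal G^{\lambda_0}}.$$

To measure damping, put
$$\lambda_\infty=\tfrac12(\lambda_0+\lambda'),\qquad a=\min\{\tfrac s2,\tfrac{3s-1}2\},\qquad |k|_*=\max(|k|,1),$$
and

$$
\begin{gathered}
\lambda(t)=\lambda_\infty+\frac{\lambda_0-\lambda_\infty}{(1+t)^{a}},\qquad r_k(t)=1+|k|_*(1+t),\\
\|F\|_{\rm d}^2=\sum_k\sup_{t\ge0}\frac{e^{2\lambda(t)r_k(t)^s}|F_k(t)|^2}{(1+t)^2}.
\end{gathered}\tag{1.3}
$$

**Theorem 1.** *Let $\mu$ satisfy* **(S)**. *There is a linear space $\mathcal Y$ of admissible data, the sum of a finite-dimensional space and of all pure fields $(0,E,B)$ with frequencies above some threshold, with the following property. For $1/3<s<s_1$ and $\lambda_0>\lambda'>0$ there are $\epsilon_1>\epsilon_0>0$ such that, for every admissible $X$ with $\epsilon=\|X\|\le\epsilon_0$:*

1. *There is $Y(X)\in\mathcal Y$ with $\|Y(X)\|\lesssim\epsilon$ such that the solution with data $X+Y(X)$ is global and $\|F\|_{\rm d}\lesssim\epsilon$. For some $h_\infty\in\mathcal G^{\lambda'}$ and all $t\ge0$,*
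$$
\begin{gathered}
|F_k(t)|\lesssim\epsilon\, e^{-\lambda'(|k|_*(1+t))^s},\\
\|h(t,x+tv,v)-h_\infty\|_{\mathcal G^{\lambda'}}\lesssim\epsilon\, e^{-(\lambda_0-\lambda')t^s/4}.
\end{gathered}\tag{1.4}
$$
2. *If $Y\in\mathcal Y$ and the data $X+Y$ give a global solution with $\|Y\|+\|F\|_{\rm d}\le\epsilon_1$, then $Y=Y(X)$.*
3. *The map $X\mapsto Y(X)$ is Lipschitz for the norm with one derivative less. Moreover $\|Y(X)-Y_{\rm lin}(X)\|\lesssim\epsilon^2$, where $Y_{\rm lin}(X)\in\mathcal Y$ is the correction that makes the linearized field decay.*

The particle components of $\mathcal Y$ can be supported in any prescribed closed ball $O\subset\{\mu>0\}$. The correction then preserves the condition $\mu+h\ge0$. Fix a nonzero $\beta\ge0$ in $\mathfrak G$ supported in $O$. Let $\mathcal Y_{\rm em}$ be the sum of all admissible pure fields and of the span of $\partial_{v_1}\beta,\partial_{v_2}\beta,\partial_{v_3}\beta$. These three functions only adjust the total current.

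**Theorem 2.** *Suppose the equilibrium is a nonincreasing function of the modulus of the momentum, that is, $g=-\varrho(|v|)v$ with $\varrho\ge0$. Let $V_\mu$ be the radius of its support, and put*
$$\kappa_0^2=\int\frac{\varrho\, v_3^2}{V_\mu^2-v_3^2}\,dv.$$
*If $\kappa_0<1$, then* **(S)** *holds for every $V_0\in[V_\mu,c)$, and one may take $\mathcal Y=\mathcal Y_{\rm em}$. If $\kappa_0\ge1$ and no $k$ has $|k|=\kappa_0$, then* **(S)** *holds for $V_0$ close enough to $V_\mu$.*

**Theorem 3.** *Suppose $\mu$ satisfies the electrostatic Penrose condition*
$$|k|^2-\int\frac{e\cdot\nabla\mu}{e\cdot v-z}\,dv\ne0\qquad(k\ne0,\ \operatorname{Im}z\ge0).$$
*Then for all large $c$, Theorem 1 holds with $\mathcal Y=\mathcal Y_{\rm em}$ and with constants independent of $c$.*

*Let $X$ have $E^\perp=B=0$ and $\iint vh=0$. Let $h^c$ be the damped solution with data $X+Y(X)$, and let $h^{\rm VP}$ solve Vlasov–Poisson with the initial distribution of $X$. Then*
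$$\sup_{t\ge0}\|(h^c-h^{\rm VP})(t,x+tv,v)\|_{\mathcal G^{\lambda'}}\to0\qquad(c\to\infty).$$
*The nonzero modes of $(E^\perp,B)$ are $O(\epsilon/c)$ in $\|\cdot\|_{\rm d}$.*

**Remark 1.** By part 2, the damped data form a graph of infinite codimension, so the correction cannot be omitted. One may also apply part 2 with smaller $s$ and smaller radii. For sufficiently small data, no other small correction then gives a small damping norm at any index above $1/3$.

**Remark 2.** Deleting the transverse variables and the mean field from the proof gives the analogous theorem for Vlasov–Poisson, relativistic or not. There $\mathcal Y$ is finite-dimensional, and one obtains a stable manifold near Penrose-unstable equilibria.

**Remark 3.** We do not describe the long-time behavior of solutions off the graph. Compact support in momentum is used essentially, so the Maxwell–Jüttner equilibrium is not covered.

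#### 1.1.1 Notation and conventions

Subscripts $k,\ell,n$ denote Fourier modes in $x$, and $\hat u(\eta)=\int e^{-i\eta\cdot v}u\,dv$. Implicit constants may depend on $\mu,V,O,s,\lambda_0,\lambda'$, and on $c$ except where we say otherwise. They never depend on $k$, $t$ or $\epsilon$. The letter $\delta$ denotes small positive constants.

## 2. Outline of the proof

### 2.1 Summary and comparison with the electrostatic proof

We take the following scheme from [3]. The distribution and the field are estimated as a coupled pair. Each product is split according to which factor has the higher frequency. A slowly decreasing radius pays for transport and for plasma echoes, and a growing high norm is paired with a bounded low norm. As in [8], we estimate the field pointwise in time. The velocity variable was used for the relativistic problem in [20].

In [3] the field is determined by the past. Here its wave component must be determined by the future, as in the Lyapunov–Perron construction of stable manifolds. This raises two difficulties.

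First, the waves must gain one derivative over their source. They do so because the particles are slower than light, an observation going back to Glassey and Strauss [7].

Second, the spatial average of $h$ converges to a limit $\nu(v)$, which is in general nonzero and shifts the wave frequencies. Treating this shift perturbatively in an integral from $t$ to $\infty$ would cost a factor $\epsilon t^{1-s}$. Linearizing around the final state is the usual remedy in soliton theory; see for example [18]. However, $\nu$ has too small a Gevrey radius for our linear damping estimate.

We therefore use two linearizations at once. The damped component is propagated forward around $\mu$. The waves are propagated backward around $\mu+\nu$, which requires only $\nu\in H^1$. An oblique projection joins the two.

### 2.2 Gevrey functional setting

In §4.1 we choose $V_1\in(V,c)$. Fix $\vartheta\in\mathfrak G$, equal to $1$ on $\{|v|\le V\}$ and compactly supported in $\{|v|<V_1\}$. Define the matrix $\alpha(v)$ by $\alpha F=\vartheta J(E+v\times B)$. As long as $h$ is supported in $\{|v|\le V\}$, the Vlasov equation reads

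$$\partial_th+v\cdot\nabla_xh+\nabla_v\cdot\big(\alpha F(\mu+h)\big)=0.\tag{2.1}$$

Let $f(t,x,v)=h(t,x+tv,v)$, so that $\hat h_n(t,\eta)=\hat f_n(t,\eta+nt)$. Define

$$
W_\sigma(t,r)=r^\sigma e^{\lambda(t)r^s},\qquad w_k^\sigma(t)=\frac{W_\sigma(t,r_k(t))}{1+t}\approx|k|_*W_{\sigma-1}(t,r_k(t)),
$$
$$
\|f(t)\|_\sigma=\|W_\sigma(t,\langle k,\eta\rangle)\hat f\|_{\ell^2L^2},\qquad \|F\|_\sigma^2=\sum_k\sup_t\big(w_k^\sigma(t)|F_k(t)|\big)^2 .
$$

Thus $\|F\|_0=\|F\|_{\rm d}$. Note that $r_k(t)=\langle k,kt\rangle$ for $k\ne0$. We write $\|X\|_\sigma$ for the norm of data with the extra weight $\langle k,\eta\rangle^\sigma$. The two tiers of norms on $f$ are collected in

$$
[\![f]\!]_\sigma=\sup_{t\ge0}\Big((1+t)^{-3}\|f(t)\|_\sigma+\|f(t)\|_{\sigma-4}+(1+t)^3\|f_0(t)-\nu\|_{H^1}\Big),\qquad \nu=f_0(\infty).
$$

With $\Lambda=\lambda_0+1$, define the majorant
$$\mathcal Mu(\eta)=\int e^{-\Lambda|\eta-\eta'|^s}|\hat u(\eta')|\,d\eta'.$$
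Let $\mathcal M^+$ be the same expression with $\Lambda+1$ in place of $\Lambda$.

### 2.3 Uniform in time estimates

**Proposition 2.1.** *Let $F$ be real and continuous in time, with $\|F\|_0$ small. Let $h(0)$ be supported in $\{|v|\le V_0\}$, with $\|h(0)\|_0\le1$. Then the solution of (2.1) is supported in $\{|v|\le V\}$, and*
$$[\![f]\!]_0\lesssim\|h(0)\|_0+\|F\|_0 .$$
*For two such solutions,*
$$[\![f-f^\sharp]\!]_{-1}\lesssim\|h(0)-h^\sharp(0)\|_{-1}+\|F-F^\sharp\|_{-1}.$$

The nonlinear sources for the two linearizations are
$$G_k=-\nabla_v\cdot\Big(\alpha\sum_\ell F_\ell\, h_{k-\ell}\Big),\qquad G_k^\infty=G_k+\nabla_v\cdot(\alpha F_k\nu).$$
Both are bilinear in $(F,f)$. Their retarded and advanced effects will be bounded by
$$
\begin{aligned}
\mathrm{Ret}_k(t)&=|k|^{-1}\int_0^t\mathcal M^+[G_k(\tau)](k(t-\tau))\,d\tau\qquad(k\neq0),\\
\mathrm{Adv}_k(t)&=|k|_*^{-1}\int_t^\infty(1+\tau)\,\mathcal M^+[G^\infty_k(\tau)](0)\,d\tau .
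\end{aligned}
$$

**Proposition 2.2.** *For $\sigma\in\{0,-1\}$ and arbitrary $F,f$,*
$$\|\mathrm{Ret}\|_\sigma+\|\mathrm{Adv}\|_\sigma\lesssim\|F\|_\sigma[\![f]\!]_\sigma .$$

These propositions are proved in §5 and §6. In §7 we combine them with the linear theory of §4 in a contraction argument.

## 3. Toolbox

Let $\bar s=(1+s)/2<1$, and write $W=W_\sigma(t,\cdot)$ and $\lambda=\lambda(t)$. The first two inequalities below are the paraproduct decomposition at the level of symbols.

**Lemma 3.1.** *If each of $x,y,z\ge1$ is at most the sum of the other two, then*
$$W(z)\lesssim W(x)e^{\bar s\lambda y^s}+W(y)e^{\bar s\lambda x^s}.\tag{3.1}$$
*If $\Xi=\Xi_1+\Xi_2$ in $\mathbb Z^3\times\mathbb R^3$, and $z,y,x$ denote $\langle\Xi\rangle,\langle\Xi_1\rangle,\langle\Xi_2\rangle$ respectively, then*
$$|W(z)-W(x)|\,x\lesssim y\,e^{\bar s\lambda y^s}\,z^{s/2}x^{s/2}W(x)+x\,e^{\bar s\lambda x^s}W(y).\tag{3.2}$$
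*Finally,*
$$w_k^\sigma(t)\lesssim w_k^\sigma(\tau)\qquad\text{for }t\le\tau.\tag{3.3}$$

*Proof.* If $y\le x$, concavity gives $z^s\le x^s+sy^s$, and $1/(2y)\le z/x\le2$. The powers of $y$ are absorbed by $e^{(\bar s-s)\lambda y^s}$. This proves (3.1).

If $y\le x/2$, then (3.2) follows from the mean value theorem, since $|W'(r)|\lesssim r^{s-1}W(r)$. If $y>x/2$, it follows from (3.1).

For (3.3), the function $r^{\sigma-1}e^{\lambda_\infty r^s}$ is increasing up to a constant factor. The function $(1+t)^{-a}r_k(t)^s$ is nondecreasing because $a\le s/2$. ∎

The Fourier transform of a compactly supported $\chi\in\mathfrak G$ is $O(e^{-L|\eta|^s})$ for every $L$. Subadditivity of $|\cdot|^s$ and the Cauchy–Schwarz inequality therefore give

$$|\widehat{\chi u}(\eta)|\lesssim\mathcal M^+u(\eta),\qquad \mathcal M^+u(\eta')\le e^{(\Lambda+1)|\eta-\eta'|^s}\mathcal M^+u(\eta),\tag{3.4}$$
$$\mathcal M^+[\partial_v(\chi u)](\eta)\lesssim(1+|\eta|)\mathcal Mu(\eta),\qquad W_\sigma(t,\langle n,\eta\rangle)\,\mathcal Mf_n(\eta)\lesssim\|f_n\|_\sigma .\tag{3.5}$$

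Here $\|f_n\|_\sigma$ is the contribution of the mode $n$ to $\|f\|_\sigma$. We also use the standard fact that $\mathfrak G$ is closed under products and under inversion of uniformly invertible matrices.

The next lemma is a form of Krein's principle that eigenvalues of definite type stay real.

**Lemma 3.2.** *Let $N_0(z)$ be a holomorphic matrix near $z_0\in\mathbb R$, Hermitian for real $z$, with $N_0'(z_0)$ definite on $\ker N_0(z_0)$. For small $r>0$ the following holds. If $N$ is holomorphic, Hermitian for real $z$, and uniformly close enough to $N_0$ on $|z-z_0|<2r$, then*
$$|N(z)^{-1}|\lesssim|\operatorname{Im}z|^{-1}\qquad\text{for }|z-z_0|\le r.$$

*Proof.* By compactness there is $b>0$ such that every unit vector $\xi$ satisfies
$$|N_0(z_0)\xi|\ge b\qquad\text{or}\qquad|\langle N_0'(z_0)\xi,\xi\rangle|\ge b.$$
In the first case $|N(z)\xi|\ge b/2$. In the second case, for $z=x+iy$,
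$$|\operatorname{Im}\langle N(z)\xi,\xi\rangle|=|y\langle N'(x)\xi,\xi\rangle+O(y^2)|\ge b|y|/2 .\qquad∎$$

## 4. Linear damping in Gevrey regularity

### 4.1 The resolvent

Fix $k\ne0$, write $u=e\cdot v$, and use the Coulomb gauge. A state is $X=(h,A,A_1)$, with $h\in L^2(\{|v|\le V\})$ and $A,A_1\in k^\perp$. Its norm and its field are
$$|X|^2=\|h\|_{L^2}^2+c^2|k|^2|A|^2+|A_1|^2,$$
$$F[X]=(E,B)=(-ik\phi-A_1,\ ik\times A),\qquad\phi=|k|^{-2}\textstyle\int h\,dv .$$
In particular $|F[X]|\lesssim|X|$.

Let $\nu$ be real, supported in $\{|v|\le V\}$, and small in $H^1$. We write $\|\nu\|=\|\nu\|_{H^1}$ and $g^\nu=\nabla_v\cdot(J(\mu+\nu))$. Since $J$ is symmetric and $\nabla_v(v\times B)$ is antisymmetric,
$$\nabla_v\cdot(\alpha F(\mu+\nu))=(E+v\times B)\cdot g^\nu.$$
The linearization of (1.1) at $\mu+\nu$ is therefore generated by
$$\mathcal L^\nu X=\Big(-ik\cdot v\,h-(E+v\times B)\cdot g^\nu,\ \ A_1,\ \ -c^2|k|^2A+\textstyle\int v^\perp h\,dv\Big).$$

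Write $\mathcal L^\nu=-i|k|H^\nu$ and $H^\nu=H_{\rm f}+K^\nu$, where $K^\nu$ contains the two coupling terms. The operator $H_{\rm f}$ is self-adjoint with spectrum $[-V,V]\cup\{\pm c\}$. The operator $K^\nu$ has finite rank, and
$$\|K^\nu\|\lesssim|k|^{-1},\qquad |(K^\nu-K^{\nu'})X|\lesssim|k|^{-1}\|\nu-\nu'\|\,|F[X]|.\tag{4.1}$$
We drop the superscript when $\nu=0$.

Let $\mathcal R^\nu(z)=(z-H^\nu)^{-1}$ and write $\mathcal R^\nu(z)X=-i|k|\tilde X$. Put $\tilde\Phi=(\tilde\phi,\tilde A)$. Then $\tilde A_1=-i|k|z\tilde A-A$, and so
$$\tilde E+v\times\tilde B=-ik\,(\varpi\cdot\tilde\Phi)-i|k|(u-z)\tilde A+A.$$
The first component of the resolvent equation gives
$$\tilde h=\tilde A\cdot g^\nu+\frac{(\varpi\cdot\tilde\Phi)\,e\cdot g^\nu}{u-z}+\frac{h-A\cdot g^\nu}{i|k|(u-z)}.\tag{4.2}$$
Insert this into the field equations, using $\int g^\nu=0$ and $\int v\otimes g^\nu=-\int J(\mu+\nu)$. The result is
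$$\mathcal D^\nu(z)\tilde\Phi=S(z)X:=\frac1{i|k|}\int\varpi\,\frac{h-A\cdot g^\nu}{u-z}\,dv+\big(0,\ i|k|zA-A_1\big),\tag{4.3}$$
where $\mathcal D^\nu$ is (1.2) for $\mu+\nu$. Thus, off $[-V,V]$, the spectrum of $H^\nu$ consists of the zeros of $\det\mathcal D^\nu$.

For $\operatorname{Im}z>0$ we have
$$\frac1{u-z}=i\int_0^\infty e^{-i\theta(u-z)}\,d\theta.\tag{4.4}$$
It follows that the integral in (1.2) is bounded on the closed upper half-plane, and that its boundary values belong to $\mathfrak G$, uniformly in $e$. Also $\mathcal D(\bar z)=\overline{\mathcal D(z)}$.

Hence, for large $k$, all zeros lie near $\pm c$. For each remaining $k$ there are finitely many zeros, by **(S)**(a). Choose $V_1\in(V,c)$ so that no zero, for any $k$, lies in $[-V_1,V_1]$.

Call $k$ *high* if $c|k|$ exceeds a large constant and all zeros lie in the two discs $|z\mp c|<(c-V_1)/2$. For such $k$, let $\mathcal C$ be the boundary of these discs. For the finitely many other $k$, let $\mathcal C$ consist of small circles around the zeros with $\operatorname{Im}z\ge0$. Define
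$$P^\nu=\frac1{2\pi i}\oint_{\mathcal C}\mathcal R^\nu(z)\,dz .$$

### 4.2 The waves

We identify a function $G(v)$ with the state $(G,0,0)$.

**Lemma 4.1.** *For small $\nu,\nu'$ and $t\le0$,*
$$\|e^{t\mathcal L^\nu}P^\nu\|\lesssim1,\qquad\|P^\nu-P^{\nu'}\|\lesssim\|\nu-\nu'\|,\tag{4.5}$$
$$|P^\nu G|\lesssim|k|^{-1}\mathcal M^+G(0),\tag{4.6}$$
$$|(e^{t\mathcal L^\nu}P^\nu-e^{t\mathcal L^{\nu'}}P^{\nu'})G|\lesssim(1+|t|)\,\|\nu-\nu'\|\,|k|^{-1}\mathcal M^+G(0),\tag{4.7}$$
$$|(P^\nu-P^{\nu'})X|\lesssim\|\nu-\nu'\|\sup_{\zeta\in\mathcal C}|F[\mathcal R(\zeta)X]|.\tag{4.8}$$
*There is a space $\mathcal Y_k$ such that $P:\mathcal Y_k\to\operatorname{Ran}P$ is an isomorphism with uniformly bounded inverse. For high $k$ it is the space of pure fields.*

*For high $k$ the constants are also uniform in $c\ge2V_1$, and (4.6) gains a factor $1/c$.*

*Proof.* **Step 1: bounds on $\mathcal C$.** For high $k$, a Neumann series gives $\|\mathcal R^\nu\|\lesssim1/c$ on $\mathcal C$, whose length is $O(c)$. It also shows that $P^\nu$ is within $O(1/(c|k|))$ of the orthogonal projection onto the pure fields. This gives the assertion on $\mathcal Y_k$ for high $k$. For the other $k$ we have $\|\mathcal R^\nu\|\lesssim1$ on $\mathcal C$.

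The resolvent identity and (4.1) now give the second bound in (4.5). They also give
$$|F[\mathcal R^{\nu'}X]|\lesssim|F[\mathcal RX]|,$$
and hence (4.8).

Next, with $\mathcal R_{\rm f}=(z-H_{\rm f})^{-1}$, the function $\mathcal R_{\rm f}G=G/(z-u)$ is holomorphic inside $\mathcal C$. Therefore
$$P^\nu G=\frac1{2\pi i}\oint_{\mathcal C}\mathcal R^\nu K^\nu\frac{G}{z-u}\,dz .\tag{4.9}$$
The operator $K^\nu$ sees $G/(z-u)$ only through $\int\varpi G/(z-u)\,dv$. Insert $\vartheta$ in this integral and apply (3.4). This proves (4.6), with the gain $1/c$ for high $k$. It also proves (4.7) at $t=0$.

**Step 2: boundedness of the group.** A circle around a zero with $\operatorname{Im}z>0$ lies in the upper half-plane. Its contribution is bounded, because $|e^{-i|k|tz}|\le1$ there for $t\le0$.

Inside the other circles we claim that
$$\|\mathcal R^\nu(z)\|\lesssim|\operatorname{Im}z|^{-1}.\tag{4.10}$$
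For the finitely many $k$ that are not high, this follows from **(S)**(b), Lemma 3.2 and (4.2)–(4.3).

For high $k$, put $Q=\operatorname{diag}(1,c^{-1})$. Inside the discs,
$$|k|^{-2}Q\mathcal D^\nu Q=\operatorname{diag}(1,z^2/c^2-1)+O\big(1/(c|k|^2)\big).$$
By Lemma 3.2 in the variable $z/c$, the inverse of this matrix is $O(c/|\operatorname{Im}z|)$. Since $|QS(z)X|\lesssim|X|/c$, we obtain
$$|\tilde\phi|+c|\tilde A|\lesssim\frac{|X|}{|k|^2|\operatorname{Im}z|}.$$
Together with (4.2) and the formula for $\tilde A_1$, this proves (4.10).

By (4.10), the eigenvalues inside these circles are real and semisimple, and their individual spectral projections are uniformly bounded. Their number is at most the rank of $P$. The first bound in (4.5) follows.

**Step 3: proof of (4.7).** Let $U'(t)=e^{t\mathcal L^{\nu'}}P^{\nu'}G$, and let $D(t)$ be the difference in (4.7). Then
$$(1-P^\nu)D=(P^\nu-P^{\nu'})U',$$
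$$\partial_tP^\nu D=\mathcal L^\nu P^\nu D+P^\nu(\mathcal L^\nu-\mathcal L^{\nu'})U'.$$
Apply Duhamel's formula backward in time, together with (4.1), (4.5) and (4.6).

**Step 4: the remaining spaces $\mathcal Y_k$.** Let $\mathcal Z$ be spanned by the pure fields and by the functions of class $\mathfrak G$ supported in $O$. Suppose that a linear form $l$ on $\operatorname{Ran}P$ vanishes on $P\mathcal Z$.

By (4.9), $l(PG)=\int G\,p\,dv$ for a function $p$ that is real analytic in $\{|v|<V_1\}$. This function vanishes on $O$, hence everywhere. So $l\circ P=0$, and therefore $P\mathcal Z=\operatorname{Ran}P$.

Choose $\mathcal Y_k\subset\mathcal Z$ on which $P$ is bijective, with $\mathcal Y_{-k}=\overline{\mathcal Y_k}$. ∎

### 4.3 The damped component

**Lemma 4.2.** *Let $\psi(z)=1$, or $\psi(z)=(\zeta-z)^{-1}$ with $\zeta\in\mathcal C$. If $X=(h,A,A_1)$ with $h$ smooth, then for $t\ge0$,*
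$$
\big|F[\psi(H)e^{t\mathcal L}(1-P)X]\big|\lesssim|k|^{-1}\mathcal M^+h(kt)+e^{-(\Lambda+1)|kt|^s}\big(|k||A|+|A_1|\big).
$$

*Proof.* Let $\Gamma$ consist of the segment $[-V_1,V_1]+i0$ and an arc in the lower half-plane joining its ends. Choose the arc to enclose the zeros with $\operatorname{Im}z<0$ and to leave $\mathcal C$ outside. For all high $k$ we use the same semicircle.

Put $\theta=|k|t$ and $T(z)(\phi,A)=(-e\phi+zA,\ e\times A)$. By the functional calculus and (4.3), the field to be estimated is
$$\frac1{2\pi i}\oint_\Gamma e^{-i\theta z}N(z)\,S(z)X\,dz,\qquad N=\psi\,T\,|k|^2\mathcal D^{-1}.\tag{4.11}$$
We have dropped a term that is holomorphic inside $\Gamma$. The contour can be lowered onto the segment because $h$ is smooth and **(S)**(a) holds.

Along $\Gamma$, the matrix $N$ obeys the bounds defining $\mathfrak G$, uniformly in $k$. It is holomorphic near the two corners. If $U$ is any function with these two properties, then $j$ integrations by parts along $\Gamma$ give
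$$\Big|\oint_\Gamma e^{-i\theta z}U\,dz\Big|\le C^{j+1}j!^{1/s_1}\theta^{-j},$$
because $|e^{-i\theta z}|\le1$ on $\Gamma$. Optimizing in $j$, the integral is $O(e^{-L\theta^s})$ for every $L$. This handles the terms of $S(z)X$ that contain $A$ or $A_1$.

For the term containing $h$, choose $\chi\in\mathfrak G$ compactly supported in $(-V_1,V_1)$ and equal to $1$ near the projection of $\operatorname{supp}\vartheta$ on a line. Extend $\chi$ by zero on the arc.

Near the support of $1-\chi$, the function $\int\varpi h/(u-z)\,dv$ is holomorphic. By (3.4) it is $O(\mathcal M^+h(0))$ there. The same integration by parts bounds this part of (4.11) by
$$|k|^{-1}e^{-(\Lambda+1)\theta^s}\mathcal M^+h(0)\le|k|^{-1}\mathcal M^+h(\theta e).$$

By (4.4), the part containing $\chi$ is bounded by
$$|k|^{-1}\int_0^\infty|\widehat{\chi N}(\theta-\theta')|\,|\widehat{\varpi h}(\theta'e)|\,d\theta'\lesssim|k|^{-1}\int e^{-(\Lambda+2)|\theta-\theta'|^s}\mathcal M^+h(\theta'e)\,d\theta'.$$
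By (3.4), this is $\lesssim|k|^{-1}\mathcal M^+h(\theta e)$. ∎

### 4.4 Isotropic equilibria: proof of Theorem 2

Take $e$ along the third axis. By symmetry $\mathcal D=\operatorname{diag}(D_L,D_T,D_T)$, where
$$D_L=|k|^2+\int\frac{\varrho\,u^2}{u^2-z^2}\,dv,\qquad\frac{D_T}z=|k|^2\Big(z-\frac{c^2}z\Big)+\int\frac{\varrho\,v_1^2}{u-z}\,dv .$$

Neither function vanishes for $\operatorname{Im}z>0$. Indeed, $D_T/z$ has positive imaginary part there. The function $D_L$ is non-real unless $z^2<0$, and in that case it is positive.

For real $z$ with $0<|z|<V_\mu$, both boundary values have nonzero imaginary part, since the marginals of $\varrho$ and $\varrho v_1^2$ are positive. Moreover $D_L(0)>0$ and $D_T(0)=-c^2|k|^2$.

On $[V_\mu,\infty)$, both $D_L$ and $D_T/z$ have positive derivative. Thus $D_T$ has exactly two real zeros $\pm z_T$, and $z_T>c$. The function $D_L$ has real zeros exactly when $|k|\le\kappa_0$, and these lie at $\pm V_\mu$ exactly when $|k|=\kappa_0$. At any common zero the two derivatives have the same sign. This proves the assertions about **(S)**.

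If $|k|>\kappa_0$, then $P$ has rank four. For a pure field $X$, the transverse part of $S(\pm z_T)X$ equals
$$\pm i|k|c^2A/z_T-A_1.$$
If $PX=0$, both expressions vanish, so $X=0$. Hence $\mathcal Y_k$ may be taken to be the space of pure fields. The mode $k=0$ is treated in §7.1. ∎

## 5. Energy estimates

We prove Proposition 2.1. Since $\int_0^\infty\|F\|_{L^\infty}dt\lesssim\|F\|_0$, the characteristics keep the support inside $\{|v|\le V\}$.

The profile satisfies
$$\partial_tf+b\cdot\nabla_{x,v}f+b_0f=q,\tag{5.1}$$
where, with $F$ evaluated at $(t,x+tv)$,
$$b=(-t\alpha F,\ \alpha F),\qquad b_0=\operatorname{div}b=(\nabla_v\cdot\alpha)F,\qquad q=-\big(\nabla_v\cdot(\mu\alpha)\big)F.$$

To justify the computations below, first truncate $F$ in $k$ and convolve $f(0)$ with a compactly supported mollifier of class $\mathfrak G$. The solution then belongs to $\mathfrak G$, so all the norms are finite. The estimates are uniform and pass to the limit.

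### 5.1 The coefficients

Define the low norm
$$\|p\|_{\rm lo}=\|\langle\Xi\rangle e^{\bar s\lambda\langle\Xi\rangle^s}\hat p\|_{\ell^1L^1}.$$
Since $\bar s<1$, it is bounded by $\|p\|_\varsigma$ for every fixed $\varsigma\in\mathbb R$.

The Fourier transforms of $b,b_0,q$ at $(\ell,\xi)$ are bounded by $(1+t)|F_\ell(t)|e^{-\Lambda|\xi-\ell t|^s}$. Hence, for $\sigma\in\{0,-1\}$ and $p\in\{b,b_0,q\}$,
$$
\|p\|_\sigma\lesssim(1+t)^2\|F\|_\sigma,\qquad\|p\|_{\sigma-4}\lesssim(1+t)^{-2}\|F\|_\sigma,\qquad\|p\|_{\rm lo}\lesssim e^{-\delta t^s}\|F\|_\sigma .\tag{5.2}
$$
The mode $\ell=0$ also obeys these bounds, because $r_0(t)$ grows in time.

### 5.2 Transport and reaction

Let $W$ be the Fourier multiplier $W_\varsigma(t,\langle k,\eta\rangle)$. Integration by parts gives
$$\langle W(b\cdot\nabla f),Wf\rangle=\langle[W,b\cdot\nabla]f,Wf\rangle-\tfrac12\langle b_0Wf,Wf\rangle.$$
Apply (3.2) to the commutator and (3.1) to $b_0f$, and then use Young's inequality. For any right side $q$ in (5.1), we obtain
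$$
\begin{aligned}
\frac12\frac d{dt}\|f\|_\varsigma^2\le{}&\big(\dot\lambda+C\|(b,b_0)\|_{\rm lo}\big)\|f\|^2_{\varsigma+s/2}\\
&+C\big(\|(b,b_0)\|_\varsigma\|f\|_{\rm lo}+\|q\|_\varsigma\big)\|f\|_\varsigma .
\end{aligned}\tag{5.3}
$$

Since $-\dot\lambda\approx(1+t)^{-1-a}$, the first term on the right is nonpositive when $\|F\|_0$ is small.

Suppose that $\|q\|_\sigma\le K(1+t)^2$ and $\|q\|_{\sigma-4}\le K(1+t)^{-2}$. Use (5.3) first with $\varsigma=\sigma-4$, together with Grönwall's inequality. Then use it with $\varsigma=\sigma$. This gives
$$(1+t)^{-3}\|f(t)\|_\sigma+\|f(t)\|_{\sigma-4}\lesssim\|f(0)\|_\sigma+K.\tag{5.4}$$

For a single solution, take $\sigma=0$ and $K\approx\|F\|_0$.

The difference $f-f^\sharp$ solves (5.1) with right side
$$(q-q^\sharp)-(b-b^\sharp)\cdot\nabla f^\sharp-(b_0-b_0^\sharp)f^\sharp.$$
By (3.1),
$$\|p_1p_2\|_\varsigma\lesssim\|p_1\|_\varsigma\|p_2\|_{\rm lo}+\|p_1\|_{\rm lo}\|p_2\|_\varsigma.$$
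Use this with (5.2) and the bounds already obtained for $f^\sharp$. Then (5.4) applies with $\sigma=-1$ and $K\approx\|F-F^\sharp\|_{-1}$.

### 5.3 The spatial average

We have
$$\partial_tf_0=-\nabla_v\cdot\Big(\alpha F_0\mu+\alpha\sum_\ell F_\ell h_{-\ell}\Big),\qquad\|h_{-\ell}\|_{H^2}\lesssim r_\ell(t)^2\|f\|_{-5}.$$
Hence $\|\partial_tf_0\|_{H^1}\lesssim e^{-\delta t^s}\|F\|_{-1}$. For two solutions, the difference of these derivatives is bounded in $H^1$ by
$$Ce^{-\delta t^s}\big(\|F-F^\sharp\|_{-1}+\|f-f^\sharp\|_{-5}\big).$$
Integrating from $t$ to $\infty$ completes the proof of Proposition 2.1. ∎

## 6. Analysis of the echoes and of the radiation

We prove Proposition 2.2. Put $\mathsf F_\ell=\sup_tw^\sigma_\ell(t)|F_\ell(t)|$ and $n=k-\ell$. By (3.5), the factors at low frequency satisfy
$$
\begin{gathered}
e^{\bar s\lambda(\tau)r_\ell(\tau)^s}|F_\ell(\tau)|\lesssim e^{-\delta(|\ell|^s+\tau^s)}\|F\|_\sigma,\\
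\langle n,\xi\rangle e^{\bar s\lambda(\tau)\langle n,\xi\rangle^s}\mathcal Mf_n(\tau,\xi)\lesssim e^{-\delta(|n|^s+|\xi|^s)}[\![f]\!]_\sigma .
\end{gathered}\tag{6.1}
$$

### 6.1 The echo kernel

The following time-response estimate is adapted from [3, 14]. It is the only place where $s>1/3$ is used.

**Lemma 6.1.** *For $k,\ell,n\ne0$, $t\ge0$ and $\xi=kt-\ell\tau$,*
$$\int_0^t\frac{1+\tau}{|\ell|}\,e^{-(\lambda(\tau)-\lambda(t))r_k(t)^s}e^{-\delta|\xi|^s}\,d\tau\lesssim|n|^2 .$$

*Proof.* We have $\int_{\mathbb R}e^{-\delta|\xi|^s/2}d\tau\lesssim1/|\ell|$. On the set where $\tau\le1$ or $|\xi|\ge\tau/2$, the factor $(1+\tau)e^{-\delta|\xi|^s/2}$ is bounded. This set therefore contributes $O(1)$.

On the remaining set, $|k|(t-\tau)=|\xi-n\tau|\ge\tau/2$. Hence $t-\tau\ge t/(3|k|)$, and
$$(\lambda(\tau)-\lambda(t))\,r_k(t)^s\gtrsim t^{s-a}|k|^{s-1}.$$
The first exponential is then $\lesssim|k|^{(1-s)/(s-a)}/t$. This is at most $|k|^2/t$, because $a\le(3s-1)/2$. The contribution of this set is thus $\lesssim|k|^2/|\ell|^2\lesssim|n|^2$. ∎

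### 6.2 The retarded term

By (3.5), with $\xi=kt-\ell\tau$,
$$
w_k^\sigma(t)\,\mathrm{Ret}_k(t)\lesssim\sum_\ell\int_0^tW_{\sigma-1}(t,r_k(t))\,(1+|k|(t-\tau))\,|F_\ell(\tau)|\,\mathcal Mf_n(\tau,\xi)\,d\tau .
$$

Since $k(t-\tau)=\xi-n\tau$, we have
$$1+|k|(t-\tau)\le(1+\tau)\langle n,\xi\rangle.$$
The factor $1+\tau$ is unnecessary when $n=0$. Write
$$W_{\sigma-1}(t,r_k(t))=e^{-(\lambda(\tau)-\lambda(t))r_k(t)^s}\,W_{\sigma-1}(\tau,r_k(t)),$$
and apply (3.1) to the decomposition $(k,kt)=(\ell,\ell\tau)+(n,\xi)$.

*Reaction.* In this part $\ell\ne0$ and the weight falls on the field. It gives
$$W_{\sigma-1}(\tau,r_\ell(\tau))|F_\ell(\tau)|\lesssim\mathsf F_\ell/|\ell|.$$
Use (6.1), followed by Lemma 6.1 if $n\ne0$ and by direct integration if $n=0$. Uniformly in $t$, this part is bounded by
$$[\![f]\!]_\sigma\sum_n(1+|n|^2)e^{-\delta|n|^s}\,\mathsf F_{k-n}.$$
Its $\ell^2_k$ norm is $\lesssim\|F\|_\sigma[\![f]\!]_\sigma$.

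*Transport.* In this part the weight falls on $f$. The term $\ell=0$ belongs here entirely. By (3.5) and (6.1), this part is bounded uniformly in $t$ by
$$\|F\|_\sigma\sum_\ell\int_0^\infty(1+\tau)e^{-\delta(|\ell|^s+\tau^s)}\|f_{k-\ell}(\tau)\|_\sigma\,d\tau .\tag{6.2}$$
By Minkowski's inequality and $\|f(\tau)\|_\sigma\le(1+\tau)^3[\![f]\!]_\sigma$, its $\ell^2_k$ norm obeys the same bound.

### 6.3 The advanced term

By (3.3) and (3.5), $\sup_tw_k^\sigma(t)\mathrm{Adv}_k(t)$ is bounded by a constant times
$$
\int_0^\infty(1+\tau)W_{\sigma-1}(\tau,r_k(\tau))\Big(|F_k|\,\|f_0-\nu\|_{L^2}+\sum_{n\ne0}|F_{k-n}|\,\mathcal Mf_n(\tau,n\tau)\Big)d\tau .
$$

The first term is $\lesssim\mathsf F_k[\![f]\!]_\sigma\int(1+\tau)^{-2}d\tau$. The subtraction of $\nu$ is needed at exactly this point.

In the sum, apply (3.1) to $r_k(\tau),r_\ell(\tau),r_n(\tau)$. When the weight falls on the field, we use (6.1) with $|\xi|=|n|\tau\ge\tau$. This gives the bound
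$$[\![f]\!]_\sigma\sum_ne^{-\delta|n|^s}\mathsf F_{k-n}.$$
When the weight falls on $f$, we obtain (6.2) again. This proves Proposition 2.2. ∎

## 7. Final steps of the proof

### 7.1 The fixed point map

Let $\mathcal Y_0$ be spanned by the constant electric fields and by the $\partial_{v_i}\beta$. The mean field and the current give coordinates on $\mathcal Y_0$. Let $\mathcal Y$ be the real data whose modes lie in the spaces $\mathcal Y_k$.

Let $\mathcal B$ be the set of pairs $(F,Y)$ such that $F$ is real and continuous in time, $B_0=0$, $Y\in\mathcal Y$, and
$$\|F\|_0+\|Y\|_0\le\epsilon_1.$$
By Fatou's lemma, $\mathcal B$ is complete for the distance of index $-1$.

Given $(F,Y)\in\mathcal B$, solve (2.1) with the initial distribution of $X+Y$. This determines $f$, $\nu$, $G$ and $G^\infty$. By Proposition 2.1, $\|\nu\|\lesssim[\![f]\!]_0\lesssim\epsilon_1$. We now define a new pair $(F',Y')$, one mode at a time.

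*The modes $k\ne0$.* Set
$$\Pi^\nu=(PP^\nu P)^{-1}PP^\nu,$$
where the inverse is taken on $\operatorname{Ran}P$. By (4.5), this is the projection onto $\operatorname{Ran}P$ along $\ker P^\nu$. It depends Lipschitz continuously on $\nu$, and $P^\nu\Pi^\nu=P^\nu$. Its restriction to $\mathcal Y_k$ has a uniformly bounded inverse.

Define successively
$$y(t)=-\int_t^\infty e^{(t-\tau)\mathcal L^\nu}P^\nu G_k^\infty(\tau)\,d\tau,\tag{7.1}$$
$$Y_k'\in\mathcal Y_k\quad\text{by}\quad\Pi^\nu(X_k+Y_k')=\Pi^\nu y(0),\tag{7.2}$$
$$Z(t)=e^{t\mathcal L}(1-P)(X_k+Y'_k)+\int_0^te^{(t-\tau)\mathcal L}(1-P)G_k(\tau)\,d\tau,\tag{7.3}$$
$$U(t)=Z(t)+\Pi^\nu\big(y(t)-Z(t)\big),\qquad F_k'=F[U].\tag{7.4}$$
By construction,
$$(1-P)U=Z,\qquad P^\nu U=y,\qquad U(0)=X_k+Y_k'.$$

*The mode $k=0$.* The matrix $\Omega^\nu=\int J(\mu+\nu)\,dv$ is symmetric and positive definite. Define $(E_0',j)$ as the solution, vanishing at $t=\infty$, of
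$$\partial_tE_0'=-j,\qquad\partial_tj=\Omega^\nu E_0'+\textstyle\int vG_0^\infty\,dv .\tag{7.5}$$
The homogeneous flow of (7.5) is bounded. It is Lipschitz in $\nu$, with constant $O(1+|t|)$.

Choose $Y_0'$ so that $X_0+Y_0'$ has mean field $E_0'(0)$ and current $j(0)$, and set $B_0'=0$. The whole construction preserves real-valuedness.

### 7.2 Proof of Theorem 1

**Contraction.** Lemma 4.1 gives $|y(t)|\lesssim\mathrm{Adv}_k(t)$. Likewise, $|E_0'|+|j|\lesssim\mathrm{Adv}_0$. Therefore
$$\|Y'\|_\sigma\lesssim\|X\|_\sigma+\|\mathrm{Adv}\|_\sigma.$$

Let
$$Z_k^*(t)=|F[Z(t)]|+\sup_{\zeta\in\mathcal C}|F[\mathcal R(\zeta)Z(t)]|.$$
Use Lemma 4.2, (3.5), and the bound $w_k^\sigma(t)\lesssim w_k^\sigma(0)e^{\Lambda|kt|^s}$. They give
$$\|Z^*\|_\sigma\lesssim\|X\|_\sigma+\|Y'\|_\sigma+\|\mathrm{Ret}\|_\sigma .$$

Since $PZ=0$, we have $\Pi^\nu Z=(PP^\nu P)^{-1}P(P^\nu-P)Z$. So (4.8) gives
$$|(\Pi^\nu-\Pi^{\nu'})Z|\lesssim\|\nu-\nu'\|Z_k^*,\qquad \Pi^0Z=0.\tag{7.6}$$
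Propositions 2.1 and 2.2 now yield
$$\|F'\|_0+\|Y'\|_0\lesssim\|X\|+\epsilon_1\|F\|_0 .\tag{7.7}$$
Hence $\mathcal B$ is mapped into itself if $\epsilon_0\ll\epsilon_1\ll1$.

Next, subtract the formulas (7.1)–(7.5) for two elements of $\mathcal B$. Two kinds of terms appear.

- Some terms contain the difference of the sources $G$ or $G^\infty$. By bilinearity and Proposition 2.2, these are bounded at index $-1$ by
$$C\epsilon_1\big(\|F-F^\sharp\|_{-1}+[\![f-f^\sharp]\!]_{-1}\big).$$
- The other terms contain the difference of an operator depending on $\nu$, applied to a quantity of size $O(\epsilon_1)$. By (4.5), (4.7) and (7.6), these are $\lesssim\epsilon_1\|\nu-\nu^\sharp\|$. The factor $1+|t-\tau|$ from (4.7) is covered by the factor $1+\tau$ in $\mathrm{Adv}$.

Since $\|\nu-\nu^\sharp\|\lesssim[\![f-f^\sharp]\!]_{-1}$, Proposition 2.1 shows that the map has Lipschitz constant $O(\epsilon_1)$. It has a unique fixed point in $\mathcal B$. By (7.7), this fixed point satisfies $\|F\|_0+\|Y\|_0\lesssim\epsilon$.

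Allowing $X$ to vary in the same estimates gives the Lipschitz bound in part 3. The correction $Y_{\rm lin}$ is obtained by setting $\nu$ and the sources equal to zero in (7.2) and (7.5). Since $\|\mathrm{Adv}\|_0\lesssim\epsilon^2$ and $\|\nu\|\lesssim\epsilon$, the quadratic bound in part 3 follows.

**The fixed point solves (1.1).** For $k\ne0$, let
$$R=\partial_tU-\mathcal LU-G_k.$$
By (7.3), $(1-P)R=0$. At the fixed point $F[U]=F_k$, and so
$$\mathcal LU+G_k=\mathcal L^\nu U+G_k^\infty.$$
By (7.1), this gives $P^\nu R=0$. Since $\operatorname{Ran}P\cap\ker P^\nu=\{0\}$, we conclude that $R=0$.

The particle component of $U$ and the function $h_k$ now solve the same forced free transport equation with the same data. They therefore coincide. The other components of $R=0$ are the transverse Maxwell equations. Gauss's law holds by the definition of $F[U]$, and the longitudinal part of Ampère's law follows from conservation of charge.

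For $k=0$, the current $\int vh_0\,dv$ satisfies the second equation of (7.5), with initial value $j(0)$. It therefore equals $j$, and the first equation of (7.5) is Ampère's law.

**Decay.** The first bound in (1.4) follows from $\|F\|_0\lesssim\epsilon$. From (5.1) and $\|f(t)\|_{-4}\lesssim\epsilon$ we obtain
$$\|\partial_tf\|_{\mathcal G^{\lambda'}}\lesssim\epsilon(1+t)^Ce^{-(\lambda_\infty-\lambda')t^s}.\tag{7.8}$$
Integration in time gives the second bound.

**Uniqueness.** Consider a solution as in part 2. Its velocity support stays in $\{|v|\le V\}$, so Proposition 2.1 applies to it.

For $k\neq0$, let $U(t)$ be its $k$-th mode. By (4.6), the decay of the field, and $\mathcal M^+h_k(t,0)\le\mathcal Mf_k(t,kt)\to0$, we have $P^\nu U(t)\to0$. Duhamel's formula from $t=\infty$ and (4.5) show that $P^\nu U$ is given by (7.1). Then (7.2)–(7.4) hold with $(F',Y')=(F,Y)$.

For $k=0$, the current converges as $t\to\infty$. Its limit is zero, because it equals $-\partial_tE_0$ and $E_0\to0$. Thus (7.5) holds as well.

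The pair $(F,Y)$ is therefore a fixed point in $\mathcal B$, and so $Y=Y(X)$. ∎

### 7.3 Proof of Theorem 3

Fix $V_0<V<V_1$ and let $c\to\infty$. Then $J\to I$ with uniform bounds in $\mathfrak G$ on the support of $\vartheta$. The estimates of §5 and §6, and those for (7.5), are thus uniform in $c$.

Let $D^{\rm VP}$ be the function in the Penrose condition. The ratio $|k|^{-2}D^{\rm VP}$ tends to $1$ as $|k|+|z|\to\infty$. By hypothesis it is therefore bounded away from zero on each closed half-plane. With $Q=\operatorname{diag}(1,c^{-1})$, we have uniformly in $k$ and $z$
$$|k|^{-2}Q\mathcal DQ=\operatorname{diag}\big(|k|^{-2}D^{\rm VP},\ z^2/c^2-1\big)+O(1/c).$$
Along $\Gamma$ the remainder is $O(1/c)$ in $\mathfrak G$ as well.

It follows that, for large $c$, every $k\ne0$ is high. Condition **(S)** holds: part (a) follows from the last display, and part (b) from the expansion inside the discs in Step 2 of Lemma 4.1. The matrix $|k|^2\mathcal D^{-1}$ obeys uniform bounds along $\Gamma$, and its transverse rows are $O(1/c)$.

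Lemmas 4.1 and 4.2 are therefore uniform in $c$, and so is Theorem 1, with $\mathcal Y=\mathcal Y_{\rm em}$.

Now suppose that $X$ has no transverse field. For $k\ne0$, three quantities gain a factor $1/c$:

- $y$ and $Y_k$, by the improved form of (4.6);
- $\Pi^\nu Z$, because $(\zeta-z)^{-1}=O(1/c)$ in (4.11);
- the transverse part of $F[Z]$, by the bound on the transverse rows.

By (7.4), the nonzero modes of $(E^\perp,B)$ are $O(\epsilon/c)$ in $\|\cdot\|_{\rm d}$.

The profiles $f^c$ have a common compact support. They are bounded in a Gevrey space of radius larger than $\lambda'$, and they satisfy (7.8) uniformly. By the Arzelà–Ascoli theorem, every sequence $c\to\infty$ has a subsequence along which $f^c$ converges in $\mathcal G^{\lambda'}$, uniformly on $[0,\infty)$. We may assume that the mean fields and the finite-dimensional corrections converge too.

The limit solves the nonrelativistic Vlasov equation with force $-\nabla\phi+E_0(t)$, where $-\Delta\phi=\int h\,dv$. Since $\int\nabla\phi\,\Delta\phi\,dx=0$, its mean current $j$ satisfies
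$$\partial_tE_0=-j,\qquad\partial_tj=n_0E_0.$$
Because $E_0$ decays, $E_0\equiv j\equiv0$.

The initial distribution of $X$ has zero current. Hence the limiting correction in the span of the $\partial_{v_i}\beta$ vanishes. The limit is thus the unique smooth solution of Vlasov–Poisson with the initial distribution of $X$, and the whole family converges to it. ∎
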